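\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defi}{Definition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem*{theo-intro}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\lam}{\underline{\lambda}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}

\begin{document}

\begin{center}
{\Large\bf Parallel fusion and the quantum Fourier transform\\[0.2em]
for wreath products of finite groups by the symmetric group}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 0.6cm
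\begin{abstract}
The quantum Fourier transform of the symmetric group $S_n$, in Young's orthogonal basis, is computed up to an error $\eps$ by a circuit whose size is polynomial in $n/\eps$ and whose depth is polynomial in $\log(n/\eps)$. The same holds for the wreath product of a finite group by $S_n$, in a basis adapted to the Jucys--Murphy idempotents, and for the Schur--Weyl decomposition of tensor space. The $n$ consecutive fusions attached to a standard tableau are rearranged into $O(\log n)$ rounds. This is done with the operator exchanging two copies of an irreducible representation of the unitary group, which is obtained from a non-adaptive sequence of weak measurements.
\end{abstract}

\section{Introduction}

The fusion procedure \cite{Ju,Ch} produces the idempotents $E_T$ of $\C S_n$ attached to standard Young tableaux. In the form given in \cite{Mo}, it adds the nodes of $T$ one after the other, using the Jucys--Murphy elements. Poulain d'Andecy \cite{PdA} extended this form to the wreath product $\tG_n$ of a finite group $G$ by $S_n$, where it gives idempotents $E_{\cT}$ indexed by standard multi-tableaux.

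\vskip .2cm
The purpose of such formulas is to make the decomposition of a group ring effective. The complete decomposition is the Fourier transform, which for the symmetric group is the unitary map
\begin{equation}\label{fourier}
\ket{\sigma}\ \longmapsto\ \sum_{\lambda\vdash n}\ \sum_{T',T}\sqrt{\frac{d_\lambda}{n!}}\ \rho_\lambda(\sigma)_{T'T}\,\ket{T',T}\ .
\end{equation}
Here $T',T$ are standard tableaux of shape $\lambda$, and $\rho_\lambda$ is the irreducible representation, of dimension $d_\lambda$, in Young's orthogonal form.

\vskip .2cm
Although (\ref{fourier}) is a matrix of size $n!$, Beals \cite{Be} showed that it is computed by a quantum circuit of polynomial size. Further constructions, for symmetric groups and wreath products, are in \cite{MRR,KS,BGO,BPS}, and circuits for the Schur--Weyl decomposition are in \cite{BCH,Kr}. Like the fusion procedure, the circuits for $S_n$ go through the chain $S_1\subset S_2\subset\dots\subset S_n$ one level at a time, so their depth is at least linear in $n$. For cyclic groups of order $2^n$, on the other hand, Cleve and Watrous \cite{CW} showed that logarithmic depth is enough.

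\vskip .2cm
The aim of this article is to show that the levels of the chain need not be treated consecutively. The main result is the following.

\begin{theo-intro}
For $n\geq1$ and $0<\eps<1/2$, the Fourier transform (\ref{fourier}) is computed, within $\eps$ in operator norm, by a quantum circuit of
\[\text{depth}\ \ \bigl(\log (n/\eps)\bigr)^{O(1)}\qquad\text{and size}\ \ (n/\eps)^{O(1)}\ .\]
For every finite group $G$, the same is true of the Fourier transform of $\tG_n$ in a basis adapted to the idempotents $E_{\cT}$.
\end{theo-intro}

\noindent To our knowledge, no circuit of polynomial size and polylogarithmic depth was known for (\ref{fourier}). The same bounds are obtained for the separation of the two factors in Schur--Weyl duality (Theorem \ref{theo-schur}). They also hold for the estimation of the matrix entries of $\rho_\lambda(\sigma)$, for which Jordan \cite{Jo} gave a polynomial-time quantum algorithm (Corollary \ref{coro}). The results concern depth only. The polynomials bounding the size have large degree, and the size is polynomial in $1/\eps$ rather than in $\log(1/\eps)$.

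\vskip .2cm
We work in tensor space, where adding a node to a diagram $\mu$ corresponds to an embedding $U_\lambda\to U_\mu\otimes\C^N$ of representations of the unitary group. The image of $E_T$ is obtained by composing $n$ such embeddings. Two parts of a tableau can be fused independently and joined afterwards, provided that one can exchange the contents of two copies of $U_\lambda$. The exchange operator is the analogue, for the unitary group, of the element $\mathsf{e}=|G|^{-1}\sum_g g\otimes g^{-1}$ of \cite{Pus,PdA}, multiplied by $\dim U_\lambda$. This factor is exponentially large, so averaging over the group does not compute the operator.

\vskip .2cm
Instead, we bring each copy of $U_\lambda$ to its highest weight vector by weak measurements, exchange the two measurement records, and run the process backwards. The measurements are not adaptive, and their cumulative effect is governed by a product of $N\times N$ matrices. This is why they can be made in parallel.

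\vskip .2cm
The fact that isotropic weak measurements lead to coherent states is due to Shojaee, Jackson, Riofr\'{\i}o, Kalev and Deutsch \cite{SJ} for spins, and is developed by Jackson and Caves \cite{JC}. Our estimate of the rate of convergence follows the viewpoint of measurement with feedback \cite{WM}. The use of this process to compute the exchange operator, and the resulting parallel fusion, appear to be new.

\vskip .4cm
Section \ref{sec-def} defines the circuits and proves two general lemmas. Section \ref{sec-tab} describes the fusion of tensor factors. The exchange operator is computed in Section \ref{sec-exch}, and the parallel fusion is carried out in Section \ref{sec-fus}. The Theorem is proved for $S_n$ in Section \ref{sec-sym} and for $\tG_n$ in Section \ref{sec-wr}.

\paragraph{Notation.} The norm of an operator is the operator norm, $A^*$ is the adjoint of $A$, and $\ii=\sqrt{-1}$. The content of the node in row $x$ and column $y$ is $y-x$. A standard tableau $T$ is identified with its sequence of shapes $\varnothing=\lambda^0\subset\lambda^1\subset\dots\subset\lambda^n$.

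\section{Definitions}\label{sec-def}

\paragraph{Circuits.} A circuit is a sequence of layers. Each layer is a product of unitary gates acting on disjoint sets of at most two qubits. The depth is the number of layers, and the size is the number of gates and qubits. Words, permutations and partitions are written as lists of binary integers, and a tableau as the list of the rows of its entries. We call such data \emph{labels}, and write $\ket{x}$ for the basis vector with label $x$.

Let $J$ be an isometry defined on a subspace of a register of qubits. A circuit $\mathsf C$ \emph{computes $J$ within $\eps$} if
\[\bigl\|\mathsf C(\psi\otimes\ket{0})-J\psi\otimes\ket{0}\bigr\|\leq\eps\|\psi\|\]
for every $\psi$ in this subspace, where $\ket0$ stands for auxiliary qubits.

\begin{defi}
A family of isometries, depending on integer parameters with sum $n$, is \emph{shallow} if, for $0<\eps<1/2$, it is computed within $\eps$ by circuits of size $(n/\eps)^{O(1)}$ and depth $(\log(n/\eps))^{O(1)}$, which can be constructed in time $(n/\eps)^{O(1)}$.
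\end{defi}

The defining inequality survives tensoring with an identity operator, and errors add under composition. Hence the inverse of a shallow isometry, defined on its image, is shallow. So is any isometry obtained from finitely many shallow families by polylogarithmically many rounds, each made of polynomially many operations on disjoint registers. We use two standard facts.

\vskip .2cm
\noindent\textbf{(S1)} Let $f$ be in NC, that is, computed by uniform Boolean circuits of polynomial size and polylogarithmic depth. Then $\ket x\mapsto\ket{x,f(x)}$ is shallow, and so is $\ket x\mapsto(-1)^{f(x)}\ket x$ when $f$ is Boolean. If $f$ has a left inverse in NC, then $\ket x\mapsto\ket{f(x)}$ is shallow. The class NC contains sorting, counting, iterated products of permutations and of matrices, determinants, and arithmetic and square roots to polynomially many binary places (see \cite{BCoH,Ber}). In particular a label can be copied, so as to control many operations at once.

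\vskip .2cm
\noindent\textbf{(S2)} Let $\psi_x$ be polynomially many explicit unit vectors on logarithmically many qubits, with non-negative coordinates. Then $\ket x\mapsto\ket x\,\psi_x$ is shallow. Indeed the qubits are prepared one by one, by rotations whose angles are read from a table \cite{GR}.

\paragraph{Projection of a vector.} The first lemma replaces amplitude amplification, which is sequential, by parallel repetition. Devices of this kind are used in the synthesis of quantum states, see \emph{e.g.} \cite{Ro}.

\begin{lemm}\label{lemm-amp}
Let $\psi_x$ be unit vectors and $Q_x$ orthogonal projectors such that $p_x:=\|Q_x\psi_x\|^2\geq1/n$. Assume that the isometries
\[\ket x\mapsto\ket x\,\psi_x\qquad\text{and}\qquad\ket x\,\psi\mapsto\ket x\bigl(\ket1\,Q_x\psi+\ket0\,(1-Q_x)\psi\bigr)\]
are shallow. Then $\ket x\mapsto\ket x\,w_x$ is shallow, where $w_x:=p_x^{-1/2}Q_x\psi_x$.
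\end{lemm}
\emph{Proof.} We omit $x$, which is kept throughout. Let $M$ be a power of $2$ and prepare $\psi^{\otimes M}$. We have $\psi^{\otimes M}=\sum_F\psi_F$, where, for $F\subset\{1,\dots,M\}$, the vector $\psi_F$ is obtained by applying $Q$ to the factors in $F$ and $1-Q$ to the others.

Compute $F$ by the second isometry. Then prepare $|F|^{-1/2}\sum_{t\in F}\ket t$ in a new register, by (S2) and (S1); a fixed vector is used if $F$ is empty. Finally erase $F$ by the inverse of the second isometry. We compare the result with
\[\Phi:=\frac1{\sqrt{Mp}}\sum_F\sum_{t\in F}\ket t\,\psi_F=\frac1{\sqrt M}\sum_{t=1}^M\ket t\ \psi^{\otimes(t-1)}\otimes w\otimes\psi^{\otimes(M-t)}\ .\]
For the weights $\|\psi_F\|^2$, the number $|F|$ is binomial with parameters $M$ and $p$. So the squared distance to $\Phi$ is
\[\sum_F\|\psi_F\|^2\Bigl(1-\sqrt{\tfrac{|F|}{Mp}}\Bigr)^2\leq\sum_F\|\psi_F\|^2\Bigl(1-\tfrac{|F|}{Mp}\Bigr)^2\leq\frac1{Mp}\ .\]
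In $\Phi$, exchange the factors $1$ and $t$. The $M-1$ copies of $\psi$ and the uniform superposition of the $\ket t$ can now be erased, leaving $w$. It suffices to take $M$ of order $n/\eps^2$.\hfill$\square$

\paragraph{Action of a unitary matrix.} The second lemma rests on the classical fact that an orthogonal matrix acts on oscillators by a linear change of variables. To the best of our recollection, a statement of this kind is due to B.~Nehoran and H.~Yuen. We include a proof and claim no novelty for it.

\begin{lemm}\label{lemm-unit}
For $N\geq1$ and $0<\delta<1/2$, there are a number $\eta\geq(\delta/N)^{O(1)}$ and a circuit of size $(N/\delta)^{O(1)}$ and depth $(\log(N/\delta))^{O(1)}$ with the following property. Let $u$ be a unitary $N\times N$ matrix, and let $\tilde u$ be a matrix written with $O(\log(N/\delta))$ binary places such that $\|\tilde u-u\|\leq\eta$. Then the circuit computes $\ket{\tilde u}\,\psi\mapsto\ket{\tilde u}\,u\psi$, $\psi\in\C^N$, within $\delta$.
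\end{lemm}
\emph{Proof.} Write $u=u'+\ii u''$ with $u',u''$ real. The real orthogonal matrix $A=\left(\begin{smallmatrix}u'&-u''\\u''&u'\end{smallmatrix}\right)$, of size $M=2N$, sends $(\psi,-\ii\psi)$ to $(u\psi,-\ii u\psi)$. After adjoining one qubit, it is thus enough to apply $A$ to a unit vector $\psi\in\C^M$, given an approximation $\tilde A$.

\vskip .1cm
By (S1), write the $j$-th basis vector of $\C^M$ as a string of $M$ bits with a single $1$, in place $j$. Put $M$ zeros in front of it. Let
\[\gamma_0(t):=\pi^{-1/4}e^{-t^2/2}\ ,\qquad\gamma_1(t):=\sqrt2\,t\,\gamma_0(t)\ ,\qquad\Lambda:=\eta\,(\Z+\tfrac12)\ ,\]
and let $B\geq M$ be a parameter. Replace each bit $b$ by the normalization of $\sum_{t\in\Lambda,\,|t|<B}\gamma_b(t)\ket t$. As $\gamma_b$ has the parity of $b$, this is done by preparing the absolute value of $t$ according to $b$, by (S2), and applying a Hadamard gate to $b$, which becomes the sign of $t$.

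Comparing Riemann sums with integrals, we see that the result is within $O(M(\eta+B^{-1}))$ of the following function on $\Lambda^M\times\Lambda^M$:
\[F_\psi(x,y):=\sqrt2\,\Bigl(\sum_j\psi_jy_j\Bigr)\Gamma(x,y)\ ,\qquad\Gamma(x,y):=\prod_{j=1}^M\eta\,\gamma_0(x_j)\gamma_0(y_j)\ .\]

Now make the three substitutions
\[x\leftarrow x+[\tilde Ay]\ ,\qquad y\leftarrow y-[\tilde A^{t}x]\ ,\qquad x\leftarrow x+[\tilde Ay]\ ,\]
where $[\,\cdot\,]$ rounds each coordinate to $\eta\Z$. They define a permutation $\tau$ of the grid, which is computed by (S1); logarithmically many spare bits prevent overflow. With $A$ in place of $\tilde A$ and no rounding, they would give the orthogonal map $R(x,y)=(Ay,-A^tx)$, for which
\[F_\psi\bigl(R^{-1}(x,y)\bigr)=F_{A\psi}(y,x)\ .\]

For a point $z$ of the grid with $|z|\leq B$, we have $|\tau^{-1}z-R^{-1}z|=O(\eta B)$. Moreover $|\nabla F_\psi(w)|\leq\sqrt2(1+|w|^2)\Gamma(w)$, and $\Gamma$ is invariant under rotations. If $\eta B^2\leq1$, it follows that
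\[\bigl|F_\psi(\tau^{-1}z)-F_\psi(R^{-1}z)\bigr|=O(\eta B^3)\,\Gamma(z)\ .\]
The sum of $\Gamma^2$ over the grid is $O(1)$. The squared norm of $F_{A\psi}$ outside the ball $|z|\leq B$ is $O(M/B^2)$, by Markov's inequality. Both $F_\psi\circ\tau^{-1}$ and $F_\psi\circ R^{-1}$ have norm $1+O(M\eta)$, so the first function also has small norm outside the ball. Choosing $B$ polynomially large and then $\eta$ polynomially small makes all errors less than $\delta/10$. It remains to exchange $x$ and $y$ and to undo the encoding.\hfill$\square$

\section{Standard tableaux and idempotents in tensor space}\label{sec-tab}

\paragraph{1. Tensor space.} Let $\cV:=\C^N$, with orthonormal basis $e_1,\dots,e_N$, and let $H_m:=\cV^{\otimes m}$. The group $S_m$ permutes the factors, and $g\in GL_N(\C)$ acts by $\varrho(g):=g^{\otimes m}$. We write $\hat h$ for the action of a matrix $h$ as an element of the Lie algebra, and $X_{ij}$ for that of the matrix units. Partitions in Sections \ref{sec-tab}--\ref{sec-fus} have at most $N$ rows.

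For $\lambda\vdash m$, let $\xi_\lambda\in H_m$ be the tensor product, over the columns of $\lambda$, of the normalized antisymmetric tensors $e_1\wedge\dots\wedge e_k$, where $k$ is the length of the column. It is a highest weight vector of weight $\lambda$, and generates an irreducible $GL_N(\C)$-module $U_\lambda\subset H_m$. Vectors in the corresponding isotypic component $H_m^\lambda$ are said to be \emph{of type $\lambda$}. We use Schur--Weyl duality, and Pieri's rule that $U_\mu\otimes\cV$ is the sum, without multiplicities, of the $U_\lambda$ with $\lambda$ obtained by adding a node to $\mu$ \cite{GW}.

The Casimir operator is
\begin{equation}\label{casimir}
C:=\sum_{i,j}X_{ij}X_{ji}=mN+2\sum_{1\leq i<j\leq m}(i,j)\ .
\end{equation}
It acts on $H_m^\lambda$ by $c(\lambda)$, where $c(\nu):=\sum_i\nu_i(\nu_i+N+1-2i)$. The commutation relations give
\begin{equation}\label{raise}
\sum_{i<j}X_{ji}X_{ij}=\frac{c(\lambda)-c(\nu)}2\qquad\text{on vectors of type $\lambda$ and weight $\nu$.}
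\end{equation}
Let $\Pi$ be the orthogonal projector of $H_m$ on the span of all highest weight vectors. The operator in (\ref{raise}) is positive semidefinite and its kernel is the image of $\Pi$. Its eigenvalues are integers, since $c(\nu)\equiv mN$ modulo $2$. Therefore
\begin{equation}\label{gap}
\sum_{i<j}X_{ji}X_{ij}\ \geq\ 1-\Pi\ .
\end{equation}

\paragraph{2. Fusion of one factor.}
\begin{lemm}\label{lemm-phi}
Let $\lambda$ be obtained from $\mu$ by adding a node in row $a$. There is a unique equivariant isometry $\varphi_{\lambda/\mu}:U_\lambda\to U_\mu\otimes\cV$ such that
\begin{equation}\label{phi}
\varphi_{\lambda/\mu}(\xi_\lambda)=\sqrt p\ \xi_\mu\otimes e_a+\sum_{j<a}w_j\otimes e_j
\end{equation}
with $p>0$ and $w_j\in U_\mu$. Moreover $p\geq1/a$.
\end{lemm}
\emph{Proof.} Let $\sum_jw_j\otimes e_j$ be a unit highest weight vector of weight $\lambda$ in $U_\mu\otimes\cV$. It is unique up to a phase. The weight of $w_j$ is that of $\xi_\mu$, increased by $1$ in place $a$ and decreased by $1$ in place $j$. So $w_j=0$ for $j>a$, and $w_a\in\C\xi_\mu$.

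The highest weight condition reads $X_{il}w_j=-\delta_{ij}w_l$ for $i<l$. Applying (\ref{raise}) to $w_j$, with $j<a$, we find
\[\sum_{l>j}\|w_l\|^2=(r_j-1)\|w_j\|^2\ ,\qquad r_j:=\mu_j-\mu_a+a-j\ .\]
Thus $\sum_{l>j}\|w_l\|^2=(1-1/r_j)\sum_{l\geq j}\|w_l\|^2$. Since $r_j\geq a-j+1$, we get
\[p=\|w_a\|^2=\prod_{j<a}\Bigl(1-\frac1{r_j}\Bigr)\geq\prod_{r=2}^a\Bigl(1-\frac1r\Bigr)=\frac1a\ .\]
The phase is then fixed by (\ref{phi}).\hfill$\square$

\vskip .2cm
\noindent\textbf{Example.} For $\mu=(2)$ and $\lambda=(2,1)$ we have $r_1=3$, and
\[\varphi_{\lambda/\mu}(\xi_\lambda)=\sqrt{\tfrac23}\ e_1\otimes e_1\otimes e_2-\sqrt{\tfrac16}\,(e_1\otimes e_2+e_2\otimes e_1)\otimes e_1\ .\]

\paragraph{3. Consecutive fusions.} Let $T=(\lambda^0,\dots,\lambda^n)$ be a standard tableau of shape $\lambda$. For $0\leq i<j\leq n$, the composition of the isometries of Lemma \ref{lemm-phi} from $\lambda^j$ down to $\lambda^i$ is an equivariant isometry
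\[\iota_{i,j}\ :\ U_{\lambda^j}\longrightarrow U_{\lambda^i}\otimes\cV^{\otimes(j-i)}\ \subset H_j\ .\]
By construction,
\begin{equation}\label{compose}
\iota_{i,j}=(\iota_{i,l}\otimes\mathrm{Id})\circ\iota_{l,j}\qquad\text{for $i<l<j$.}
\end{equation}
Set $\iota_T:=\iota_{0,n}$. By Pieri's rule, $H_n$ is the orthogonal sum of the subspaces $\iota_T(U_\lambda)$.

Now $c(\lambda)-N|\lambda|$ is twice the sum of the contents of $\lambda$. So (\ref{casimir}) shows that the Jucys--Murphy element $j_k:=\sum_{i<k}(i,k)$ acts on $\iota_T(U_\lambda)$ by the content $\mathrm c_k$ of the node of $T$ containing $k$. Hence $\iota_T(U_\lambda)$ is the image of the idempotent $E_T$.

Recall Young's orthogonal form \cite{JK}. For $s_i=(i,i+1)$ and $r=\mathrm c_{i+1}-\mathrm c_i$, it is given by
\[\rho_\lambda(s_i)v_T=r^{-1}v_T+\sqrt{1-r^{-2}}\ v_{s_iT}\ ,\]
where the second term is absent if $s_iT$ is not standard.

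\begin{prop}\label{prop-young}
For $\sigma\in S_n$ we have $\ \sigma\circ\iota_T=\sum_{T'}\rho_\lambda(\sigma)_{T'T}\ \iota_{T'}$.
\end{prop}
\emph{Proof.} It is enough to take $\sigma=s_i$. By (\ref{compose}), we may consider the action of the transposition $s$ of the last two factors on the highest weight vectors of weight $\lambda^{i+1}$ in $U_\kappa\otimes\cV\otimes\cV$, where $\kappa=\lambda^{i-1}$. This space has the orthonormal basis formed by the vectors $\iota_{i-1,i+1}(\xi_{\lambda^{i+1}})$ for $T$ and, if it is standard, for $s_iT$.

The relation $s_ij_{i+1}=j_is_i+1$ gives the diagonal entries of $s$. As $s$ is unitary, it also gives the modulus of the other entries. It remains to check that these are positive when the space has dimension $2$.

Let $a<b$ be the rows of the two added nodes, and write $z_{ab}$ and $z_{ba}$ for the basis vectors, according to the order in which the nodes are added. By (\ref{phi}), the coefficient of $\xi_\kappa\otimes e_a\otimes e_b$ is positive in $z_{ab}$, zero in $z_{ba}$, and positive in $sz_{ba}$. So the coefficient of $z_{ab}$ in $sz_{ba}$ is positive. The other entry is the same because $s$ is self-adjoint.\hfill$\square$

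\section{Exchange operator}\label{sec-exch}

We have $H_m^\lambda\cong\mathrm{Hom}_{GL_N}(U_\lambda,H_m)\otimes U_\lambda$. So there is a unitary operator $\PP$ on $\bigoplus_\lambda H_m^\lambda\otimes H_m^\lambda$ defined by
\begin{equation}\label{def-P}
\PP\bigl(\iota(u)\otimes\iota'(u')\bigr)=\iota(u')\otimes\iota'(u)
\end{equation}
for $u,u'\in U_\lambda$ and equivariant maps $\iota,\iota':U_\lambda\to H_m$. It exchanges the two vectors of $U_\lambda$ and leaves the two embeddings in place. In this section the parameters are $m\geq 1$ and $N$.

\begin{prop}\label{prop-P}
The operator $\PP$ is shallow. So is the computation of the type, that is, the isometry $\sum_\lambda\psi^\lambda\mapsto\sum_\lambda\ket\lambda\,\psi^\lambda$, where $\psi^\lambda\in H_m^\lambda$.
\end{prop}
\emph{Proof.} Let $\cC=\sum_x\ket x\otimes A_x$ be the isometry given by Proposition \ref{prop-cool} below. We call its first register the \emph{record}. Put $\cC':=(1\otimes\Pi)\,\cC$, so that $\|\cC-\cC'\|\leq\delta$.

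Each $A_x$ is a linear combination of operators $\varrho(k)$, so it commutes with equivariant maps. Consequently
\begin{equation}\label{record}
\cC'\iota(u)=r_\lambda(u)\otimes\iota(\xi_\lambda)\ ,\qquad r_\lambda(u):=\sum_x\langle\xi_\lambda,A_xu\rangle\ket x\ ,
\end{equation}
where $r_\lambda$ does not depend on $\iota$. If $\Sigma$ is the exchange of the two records, then (\ref{record}) gives
\[\Sigma\,(\cC'\otimes\cC')=(\cC'\otimes\cC')\,\PP\ .\]
Hence $\|\Sigma(\cC\otimes\cC)-(\cC\otimes\cC)\PP\|\leq4\delta$. So $\PP$ is computed within $O(\delta)$ by running the circuit for $\cC$ on both registers, exchanging the records, and running both circuits backwards.

By (\ref{record}) again, the part of $\cC'\psi^\lambda$ lying in $H_m$ has weight $\lambda$. The type is therefore computed within $O(\delta)$ by running the circuit for $\cC$, counting the letters of the word in $H_m$ by (S1), and running the circuit backwards.\hfill$\square$

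\begin{prop}\label{prop-cool}
For $0<\delta<1/2$ there is an isometry $\cC=\sum_x\ket x\otimes A_x$, defined on $H_m$, with the following properties.
\begin{itemize}
\item[(i)] Each $A_x$ is a linear combination of operators $\varrho(k)$ with $k$ unitary.
\item[(ii)] $\cC$ is computed within $\delta$ by a circuit of size $(mN/\delta)^{O(1)}$ and depth $(\log(mN/\delta))^{O(1)}$.
\item[(iii)] $\|(1\otimes(1-\Pi))\,\cC\|\leq\delta$.
\end{itemize}
\end{prop}
\emph{Proof.} Let $D:=N^2$. Let $h_1,\dots,h_D$ be an orthonormal basis of the Hermitian matrices for the trace form, so that $\sum_a\hat h_a^2=C$. Let $\theta>0$ and an integer $t$ be chosen later. For $x\in\{\pm1\}^D$, define the ordered products
\[K(x):=\prod_{a=1}^D\frac{\cos(\theta\hat h_a)+x_a\sin(\theta\hat h_a)}{\sqrt2}\ ,\qquad g(x):=\prod_{a=1}^De^{\theta x_ah_a}\ .\]
We have $\sum_xK(x)^*K(x)=1$.

Every invertible matrix is uniquely the product of a unitary matrix and an upper triangular matrix with positive diagonal. We call them its unitary and triangular parts. For $x=(x^1,\dots,x^t)$ with $x^s\in\{\pm1\}^D$, let $k_s$ be the unitary part of $g_s:=g(x^s)\cdots g(x^1)$, with $k_0=1$. Set
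\begin{equation}\label{def-A}
A^{(s)}:=\varrho(k_s)^{-1}K(x^s)\cdots K(x^1)\ ,\qquad A_x:=A^{(t)}\ .
\end{equation}
Then $\cC$ is an isometry and (i) holds.

\vskip .2cm
\noindent\emph{The circuit.} The record has $tD$ qubits, with basis $\ket{\pm1}$, and each is prepared in the state $(\ket1+\ket{-1})/\sqrt2$. For a label $y=(y^s_a)$ of the record, let $u(y)$ be the product of the unitary matrices $e^{\ii\theta y_a^sh_a}$, taken in the same order as the factors in (\ref{def-A}). Compute an approximation of $u(y)$ by (S1), apply it to the $m$ factors of $H_m$ by Lemma \ref{lemm-unit}, and erase the approximation.

Next apply the gate $\ket y\mapsto2^{-1/2}\sum_{x=\pm1}e^{-\ii\pi xy/4}\ket x$ to each qubit of the record. Since
\[\frac12\sum_{y=\pm1}e^{-\ii\pi xy/4}\,e^{\ii\theta y\hat h}=\frac{\cos(\theta\hat h)+x\sin(\theta\hat h)}{\sqrt2}\ ,\]
a vector $\psi$ has been sent to $\sum_x\ket x\otimes K(x^t)\cdots K(x^1)\psi$.

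Finally compute an approximation of $k_t^{-1}$ from $x$, apply it to the $m$ factors, and erase it. This computation is in NC. Indeed the Gram--Schmidt formulas express the entries of $k_t$ as determinants divided by square roots of products of leading principal minors of $g_t^*g_t$. The singular values of $g_t$ lie between $e^{-\theta tD}$ and $e^{\theta tD}$, so polynomially many binary places suffice. Thus (ii) holds as soon as $1/\theta$ and $t$ are polynomial in $mN/\delta$.

\vskip .2cm
\noindent\emph{One step.} In the rest of the proof, $O(\theta^j)$ denotes a term whose norm is at most $\theta^j$ times a fixed polynomial in $m$ and $N$, for $\theta$ smaller than the inverse of such a polynomial. From $\cos z+x\sin z=e^{xz}(1-z^2+O(z^3))$ for $x=\pm1$, we obtain
\[K(x)=2^{-D/2}\Bigl(\varrho(g(x))(1-\theta^2C)+O(\theta^3)\Bigr)\ .\]
Fix $x^1,\dots,x^s$, and write $k=k_s$ and $x=x^{s+1}$. Let $\kappa$ and $\beta$ be the unitary and triangular parts of $k^{-1}g(x)k$. Then $k_{s+1}=k\kappa$. It follows that $A^{(s+1)}=M(x)A^{(s)}$, where
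\begin{equation}\label{def-M}
M(x):=\varrho(k\kappa)^{-1}K(x)\varrho(k)=2^{-D/2}\Bigl(\varrho(\beta)(1-\theta^2C)+O(\theta^3)\Bigr)\ ,
\end{equation}
and $\sum_xM(x)^*M(x)=1$.

For Hermitian $h$, expand $\varrho$ of the triangular part of $e^h$ as $1+B(h)+q(h)+\cdots$, with $B$ linear and $q$ quadratic in $h$. Here $B(h)$ is the action in the Lie algebra of the diagonal part of $h$ plus twice its strictly upper triangular part. The matrices $h'_a:=k^{-1}h_ak$ form an orthonormal basis, and $k^{-1}g(x)k=\prod_ae^{\theta x_ah'_a}$. So (\ref{def-M}) becomes
\begin{equation}\label{expand}
2^{D/2}M(x)=1+\theta\sum_ax_aB(h'_a)+\theta^2\Bigl(Q+\sum_{a<b}x_ax_bQ_{ab}\Bigr)+O(\theta^3)\ ,
\end{equation}
where $Q:=\sum_aq(h'_a)-C$, and the operators $Q_{ab}$ will play no role.

The remainder in (\ref{expand}) is uniform in $k$. Indeed $\beta=1+Z$ satisfies $Z+Z^*=X-Z^*Z$, where $1+X=k^{-1}g(x)^*g(x)k$. Iterating this equation expands $Z$ as a power series in $X$, which converges on a ball of absolute radius for the Hilbert--Schmidt norm.

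The sum of a quadratic map over an orthonormal basis does not depend on the basis. Also $q$ is equivariant under conjugation by diagonal unitary matrices. Hence $Q$ is independent of $k$ and preserves weights. It also preserves types.

\vskip .2cm
\noindent\emph{The estimate.} Let $Y$ be the operator which acts by $\sum_ii(\nu_i-\lambda_i)$ on vectors of type $\lambda$ and weight $\nu$. This number is the height of $\lambda-\nu$. Therefore
\begin{equation}\label{Y}
1-\Pi\ \leq\ Y\ \leq\ mN(1-\Pi)\ ,\qquad[Y,X_{ij}]=(i-j)X_{ij}\ ,\qquad[Y,Q]=0\ .
\end{equation}
Write $B_a:=B(h'_a)$. Summing over the signs in (\ref{expand}) gives
\[\sum_xM(x)^*YM(x)=Y+\theta^2\Bigl(\sum_aB_a^*YB_a+(Q^*+Q)Y\Bigr)+O(\theta^3)\ .\]
The same calculation with $1$ in place of $Y$ shows that $Q^*+Q=-\sum_aB_a^*B_a$. The coefficient of $\theta^2$ is thus $\sum_aB_a^*[Y,B_a]$.

This sum does not depend on the orthonormal basis, so we may use the standard one. The diagonal matrix units contribute $0$. For $i<j$, the two basis vectors supported at $(i,j)$ and $(j,i)$ give $B=\sqrt2X_{ij}$ and $B=\sqrt2\,\ii X_{ij}$. Using (\ref{gap}) and (\ref{Y}), we obtain
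\[\sum_aB_a^*[Y,B_a]=-4\sum_{i<j}(j-i)X_{ji}X_{ij}\ \leq\ -4(1-\Pi)\ \leq\ -\frac4{mN}\,Y\ .\]

Let $y_s$ be the norm of $\sum(A^{(s)})^*YA^{(s)}$, where the sum is over $x^1,\dots,x^s$. Since $\sum(A^{(s)})^*A^{(s)}=1$, we have shown that
\[y_{s+1}\leq\Bigl(1-\frac{4\theta^2}{mN}\Bigr)y_s+O(\theta^3)\ .\]
Hence $y_t\leq mNe^{-4\theta^2t/(mN)}+O(\theta)$. Take $\theta$ equal to $\delta^2$ divided by a large enough polynomial in $m$ and $N$, and take $t=\lceil mN\theta^{-2}\log(2mN/\delta^2)\rceil$. Then $y_t\leq\delta^2$, and (iii) follows from the first inequality in (\ref{Y}).\hfill$\square$

\vskip .2cm
\noindent\textbf{Remark.} Formula (\ref{def-M}) describes a measurement followed by a rotation which depends on all earlier outcomes. Carried out in that form, the process would have depth at least $t$. The circuit avoids this because the accumulated rotation $k_t$ is the unitary part of a product whose factors each depend on one outcome only.

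\section{Parallel fusion}\label{sec-fus}

Define the isometry $\cS$ on $H_n$ by
\begin{equation}\label{def-S}
\cS\,\iota_T(u):=\ket T\otimes u\ ,\qquad u\in U_\lambda\subset H_n\ ,
\end{equation}
where $T$ is a standard tableau of shape $\lambda\vdash n$. By Proposition \ref{prop-young}, it separates the two factors of Schur--Weyl duality. The group $S_n$ acts on the first register by Young's orthogonal form, and the unitary group acts on the second.

\begin{theo}\label{theo-schur}
The isometry $\cS$, with parameters $n$ and $N$, is shallow.
\end{theo}
\emph{Proof.} Start with $\iota_T(u)$. Compute its type $\lambda$ by Proposition \ref{prop-P}, and prepare $\xi_\lambda$ in a new copy of $H_n$ by Lemma \ref{lemm-leaf} below. Applying $\PP$ gives $\ket\lambda\ \iota_T(\xi_\lambda)\otimes u$. The last register will not be used again.

For $0\leq i<j\leq n$, put
\[z_{i,j}:=\iota_{i,j}(\xi_{\lambda^j})\in H_j\ ,\]
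so that $\iota_T(\xi_\lambda)=z_{0,n}$. Proposition \ref{prop-split} below replaces $z_{i,j}$ by $\ket{\lambda^l}\,z_{i,l}\otimes z_{l,j}$, for any $l$ with $i<l<j$. We take $l=\lfloor(i+j)/2\rfloor$ and repeat, treating in parallel all the intervals of length at least $2$. After $\lceil\log_2n\rceil$ rounds, and fewer than $n$ such operations, we have
\[\ket{\lambda^1,\dots,\lambda^n}\ z_{0,1}\otimes z_{1,2}\otimes\dots\otimes z_{n-1,n}\ .\]
The vector $z_{i,i+1}=\varphi_{\lambda^{i+1}/\lambda^i}(\xi_{\lambda^{i+1}})$ depends only on $\lambda^i$ and $\lambda^{i+1}$. So all these vectors are erased in parallel, by the inverse of the second isometry of Lemma \ref{lemm-leaf}. Finally (S1) converts the sequence of shapes into $T$.

The sequence of operations does not depend on $T$ or $u$, and at each step the state lies in the domain of the isometry applied. By linearity, their composition is $\cS$.\hfill$\square$

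\begin{prop}\label{prop-split}
For $i<l<j$, there is a shallow isometry which, for every $T$, sends $z_{i,j}$ to $\ket{\lambda^l}\,z_{i,l}\otimes z_{l,j}$.
\end{prop}
\emph{Proof.} Write $z_{l,j}=\sum_ru_r\otimes w_r$, with $u_r\in U_{\lambda^l}$ and $w_r\in\cV^{\otimes(j-l)}$. By (\ref{compose}),
\[z_{i,j}=\sum_r\iota_{i,l}(u_r)\otimes w_r\ .\]
The first $l$ factors are thus of type $\lambda^l$. Compute this type, and insert after these factors a new copy of $H_l$ containing $\xi_{\lambda^l}$. Apply $\PP$ to the two copies of $H_l$. In (\ref{def-P}) we take $\iota=\iota_{i,l}$, and $\iota'$ is the inclusion of $U_{\lambda^l}$. This gives
\[\sum_r\iota_{i,l}(u_r)\otimes\xi_{\lambda^l}\otimes w_r\ \longmapsto\ \sum_r\iota_{i,l}(\xi_{\lambda^l})\otimes u_r\otimes w_r=z_{i,l}\otimes z_{l,j}\ .\]
The three operations are shallow by Proposition \ref{prop-P} and Lemma \ref{lemm-leaf}.\hfill$\square$

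\begin{lemm}\label{lemm-leaf}
The isometries $\ket\lambda\mapsto\ket\lambda\,\xi_\lambda$ and $\ket{\mu,\lambda}\mapsto\ket{\mu,\lambda}\,\varphi_{\lambda/\mu}(\xi_\lambda)$ are shallow.
\end{lemm}
\emph{Proof.} A permutation of $k$ letters is determined by its inversion table, which is an arbitrary element of $\prod_{i=1}^k\{1,\dots,i\}$. Both conversions are in NC, one by counting and the other by multiplying cycles. By (S2) and (S1), the uniform superposition on $S_k$ is therefore shallow, with or without signs. Preparing the signed superposition for all columns of $\lambda$ in parallel gives $\xi_\lambda$.

For the second isometry, let $a$ be the row of the added node and let $\psi:=\xi_\mu\otimes e_a$. This vector has weight $\lambda$, and $U_\lambda$ occurs once in $U_\mu\otimes\cV$. By (\ref{phi}), its component of type $\lambda$ is $\sqrt p\,\varphi_{\lambda/\mu}(\xi_\lambda)$, with $p\geq1/N$. The test for type $\lambda$ is shallow by Proposition \ref{prop-P}. So Lemma \ref{lemm-amp} applies.\hfill$\square$

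\vskip .2cm
\noindent\textbf{Remark.} In (\ref{def-S}) the vector $u$ is left in a fixed copy of $U_\lambda$, which does not depend on $T$. Unlike \cite{BCH}, we do not convert it into a superposition of Gelfand--Tsetlin patterns.

\section{Fourier transform of the symmetric group}\label{sec-sym}

Take $N=n$. We identify $\ket\sigma$ with $\sigma(e_1\otimes\dots\otimes e_n)$, and thereby $\C S_n$ with the subspace of $H_n$ of weight $(1,\dots,1)$. The vectors
\[f_{T'T}:=\sqrt{\frac{d_\lambda}{n!}}\ \sum_{\sigma\in S_n}\rho_\lambda(\sigma)_{T'T}\,\ket\sigma\]
form an orthonormal basis of $\C S_n$, and (\ref{fourier}) is the map $f_{T'T}\mapsto\ket{T',T}$. For fixed $T$, the map $v_{T'}\mapsto f_{T'T}$ is $S_n$-equivariant. By Proposition \ref{prop-young} and Schur--Weyl duality, there is then a unit vector $u_T\in U_\lambda$ such that
\begin{equation}\label{f-u}
f_{T'T}=\iota_{T'}(u_T)\qquad\text{for all $T'$.}
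\end{equation}
Let $R$ be the tableau of shape $\lambda$ filled row by row.

\begin{theo}\label{theo-sym}
The Fourier transform (\ref{fourier}) is shallow.
\end{theo}
\emph{Proof.} The inversion $\ket\sigma\mapsto\ket{\sigma^{-1}}$ is shallow by (S1). It sends $f_{T'T}$ to $f_{TT'}$, since $\rho_\lambda$ is real orthogonal. The tableau $R$ is computed from $T'$ by (S1). Using (\ref{f-u}) and Theorem \ref{theo-schur}, we perform
\begin{align*}
f_{T'T}\ &\overset{\cS}{\longmapsto}\ \ket{T'}\,u_T\ \longmapsto\ \ket{T'}\ket R\,u_T\ \overset{\cS^{-1}}{\longmapsto}\ \ket{T'}\,f_{RT}\\
&\longmapsto\ \ket{T'}\,f_{TR}\ \overset{\cS}{\longmapsto}\ \ket{T'}\ket T\,u_R\ .
\end{align*}
The vector $u_R$ depends only on $\lambda$. It is erased by the inverse of the isometry of Lemma \ref{lemm-row} below.\hfill$\square$

\begin{lemm}\label{lemm-row}
The isometry $\ket\lambda\mapsto\ket\lambda\,u_R$ is shallow.
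\end{lemm}
\emph{Proof.} Consider a word of weight $\lambda$, that is, a basis vector of $H_n$ in which each $e_a$ occurs $\lambda_a$ times. For every $a$, distribute the entries of row $a$ of $R$ bijectively among the places occupied by $a$. Let $L$ send the word to the normalized sum of all the words so obtained.

Then $L$ is an $S_n$-equivariant isometry from the weight space $\lambda$ of $H_n$ to $\C S_n$. It is shallow, given $\lambda$. Indeed we prepare the uniform superposition on $\prod_aS_{\lambda_a}$, as in Lemma \ref{lemm-leaf}, and apply a bijection which is in NC together with its inverse. It is therefore enough to prove that $u_R=L\xi_\lambda$.

The image of $L$ is fixed by right multiplication by the row group of $R$. By Young's rule \cite{JK}, the vectors of $\rho_\lambda$ fixed by this group are the multiples of $v_R$. Schur's lemma then gives $L\iota_T(\xi_\lambda)=c\,f_{TR}$ for all $T$, with one constant $c$ of modulus $1$.

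By (\ref{phi}) and induction, the coefficient of $e_1^{\otimes\lambda_1}\otimes e_2^{\otimes\lambda_2}\otimes\cdots$ in $\iota_R(\xi_\lambda)$ is positive. So the identity permutation has a positive coefficient in $L\iota_R(\xi_\lambda)$, as it does in $f_{RR}$. Hence $c=1$.

Finally, the inclusion of $U_\lambda$ in $H_n$ is a linear combination $\sum_Ta_T\iota_T$. Using (\ref{f-u}), we get $L\xi_\lambda=\sum_Ta_Tf_{TR}=\sum_Ta_T\iota_T(u_R)=u_R$.\hfill$\square$

\begin{coro}\label{coro}
The unitary operator $\ket\sigma\ket T\mapsto\ket\sigma\sum_{T'}\rho_\lambda(\sigma)_{T'T}\ket{T'}$ is shallow. Given $\sigma$, $T'$ and $T$, the number $\rho_\lambda(\sigma)_{T'T}$ can be estimated within $\eps$, with probability at least $2/3$, by a circuit of size $(n/\eps)^{O(1)}$ and depth $(\log(n/\eps))^{O(1)}$.
\end{coro}
\emph{Proof.} Adjoin $\ket R$ and apply the inverse of (\ref{fourier}), which gives $f_{TR}$. Multiply on the left by $\sigma$ using (S1), apply (\ref{fourier}), and erase $R$. This proves the first statement.

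We can thus prepare $2^{-1/2}(\ket0\ket{T'}+\ket1\,\rho_\lambda(\sigma)\ket T)$, by using the identity permutation in the first term. After a Hadamard gate on the first qubit, the outcome $0$ has probability $(1+\rho_\lambda(\sigma)_{T'T})/2$. It remains to average $O(\eps^{-2})$ parallel trials.\hfill$\square$

\vskip .2cm
\noindent\textbf{Remark.} The coefficient of $\sigma$ in $E_T$ is $(d_\lambda/n!)\,\rho_\lambda(\sigma)_{TT}$. So the corollary estimates, on their natural scale, the coefficients of the idempotents given by the fusion procedure. It also shows that the estimation problem of \cite{Jo} for $S_n$ is not complete for quantum polynomial time under NC reductions, unless every problem of that class can be solved in polylogarithmic depth.

\section{Wreath product}\label{sec-wr}

Let $G$ be a finite group. Its irreducible unitary representations are denoted by $\pi_\nu$, and act on spaces $W_\nu$ of dimension $\mathrm d_\nu$. The Fourier transform of $G$ is
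\begin{equation}\label{fourier-G}
\ket a\ \longmapsto\ \sum_{\nu,i,j}\sqrt{\frac{\mathrm d_\nu}{|G|}}\ \pi_\nu(a)_{ij}\,\ket{\nu,i,j}\ .
\end{equation}
We write the elements of $\tG_n=G^n\rtimes S_n$ as $(a,\sigma)=(a,1)(1,\sigma)$, with $a=(a_1,\dots,a_n)$.

\paragraph{Representations.} The irreducible representations of $\tG_n$ are indexed by the multi-partitions $\lam=(\lambda^{(\nu)})$ of $n$. Put $n_\nu:=|\lambda^{(\nu)}|$. A standard multi-tableau $\cT$ of shape $\lam$ is equivalent to two data. The first is its word of positions $p=(p_1,\dots,p_n)$, where $k$ lies in the component $p_k$. The second is the family of standard tableaux $T_\nu$ obtained by renumbering each component increasingly.

The representation indexed by $\lam$ is induced from $G^n\rtimes\prod_\nu S_{n_\nu}$ \cite{JK}. It is realized on $\bigoplus_{\cT}W_{\cT}$, where $W_{\cT}:=W_{p_1}\otimes\dots\otimes W_{p_n}$, and has a basis indexed by the pairs $(\cT,i)$ with $1\leq i_k\leq\mathrm d_{p_k}$. The entry of $(a,\sigma)$ in row $(\cT',i')$ and column $(\cT,i)$ is zero unless $p_k=p'_{\sigma(k)}$ for all $k$. In that case it is
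\begin{equation}\label{entry}
\prod_{k=1}^n\pi_{p'_k}(a_k)_{\,i'_k,\ i_{\sigma^{-1}(k)}}\ \prod_\nu\rho_{\lambda^{(\nu)}}(\sigma_\nu)_{T'_\nu T_\nu}\ .
\end{equation}
Here $\sigma_\nu\in S_{n_\nu}$ is the bijection induced by $\sigma$ from $\{k:p_k=\nu\}$ to $\{k:p'_k=\nu\}$, both sets being numbered increasingly.

The Jucys--Murphy elements of $\tG_n$ are $\sum_{l<k}e_{l,k}\cdot(l,k)$, where $e_{l,k}$ is the element $\mathsf e$ placed in the factors $l$ and $k$ \cite{Pus,PdA}. The element $e_{l,k}$ acts by zero if $p_l\neq p_k$, and otherwise by $1/\mathrm d_{p_k}$ times the exchange of the two factors. So the $k$-th Jucys--Murphy element acts on $W_{\cT}$ by the content of the node containing $k$, divided by $\mathrm d_{p_k}$. The idempotent $E_{\cT}$ of \cite{PdA} is therefore the projector on $W_{\cT}$.

The Fourier transform of $\tG_n$ is defined as in (\ref{fourier-G}), with the matrices (\ref{entry}). A multi-tableau is written as the list of the positions and rows of its entries.

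\begin{theo}\label{theo-wr}
Assume that (\ref{fourier-G}) is computed within $\eps/2n$ by a circuit of size $s$ and depth $d$, with labels of at most $\ell$ bits. Then the Fourier transform of $\tG_n$ is computed within $\eps$ by a circuit of
\[\text{size}\ \ ns+(n\ell/\eps)^{O(1)}\qquad\text{and depth}\ \ d+\bigl(\log(n\ell/\eps)\bigr)^{O(1)}\ ,\]
where the implied constants do not depend on $G$. In particular, for a fixed group $G$, it is shallow.
\end{theo}
\emph{Proof.} We use the usual reduction to Young subgroups (compare \cite{MRR,BPS}). Apply (\ref{fourier-G}) to $a_1,\dots,a_n$ in parallel. This produces labels $(p'_k,i'_k,j_k)$, with the amplitude
\[\prod_k\sqrt{\mathrm d_{p'_k}/|G|}\ \pi_{p'_k}(a_k)_{i'_kj_k}\ .\]
Set $p_k:=p'_{\sigma(k)}$ and $i_k:=j_{\sigma(k)}$. The map $(p',j,\sigma)\mapsto(p',p,i,(\sigma_\nu))$ and its inverse are in NC, so it is computed by (S1).

Next apply Theorem \ref{theo-sym} to each $\sigma_\nu$. At most $n$ values of $\nu$ occur, and we number them in the order of their first occurrence in $p'$. The sizes $n_\nu$ vary with $p'$. So, for each of these $n$ numbers and each $k\leq n$, we provide a circuit for $S_k$, controlled by a bit saying whether it is in use, and we route the data by (S1). These $n^2$ circuits run in parallel.

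Finally combine $(p',(T'_\nu))$ into $\cT'$ and $(p,(T_\nu))$ into $\cT$, by (S1). The amplitude of $\ket{\cT',i';\cT,i}$ is then (\ref{entry}) multiplied by the square root of
\[\prod_\nu\Bigl(\frac{\mathrm d_\nu}{|G|}\Bigr)^{n_\nu}\frac{d_{\lambda^{(\nu)}}}{n_\nu!}\ .\]
This number is the dimension of the representation divided by $|\tG_n|$, as required.\hfill$\square$

\vskip .2cm
Theorems \ref{theo-sym} and \ref{theo-wr} together give the Theorem of the Introduction.

\vskip .2cm
\noindent\textbf{Remark.} After the Fourier transform, left multiplication by $E_{\cT}$ is the projector on the labels with $\cT'=\cT$. So, for fixed $G$, the isometry $\psi\mapsto\sum_{\cT}\ket{\cT}\,E_{\cT}\psi$ of $\C\tG_n$ is shallow. The labels $i'$ refine this decomposition into one by primitive idempotents, whether or not $G$ is Abelian.

\end{document}
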